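# Completeness of the fusion relations for rational spin chains of arbitrary Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra we prove that the fusion relations, together with the pole bounds imposed by the R-matrices, determine the transfer matrix spectrum exactly. This holds for every twist and every real simple Yangian module, in particular for every irreducible tensor product of Kirillov–Reshetikhin modules. For every regular semisimple twist, the space of states is free of rank one over the algebra that these relations define. We deduce completeness of the analytic Bethe ansatz, separated bases in the sense of Maillet and Niccoli, and simplicity of the spectrum of unitary chains, including homogeneous ones.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra of rank $r$, with simply connected group $G$, maximal torus $H$ and Yangian $\mathsf Y$. All modules are finite-dimensional. For simple modules $L,V$, let $R_{L,V}(u)$ be the rational R-matrix that fixes the product of the highest weight vectors, and let $D_{L,V}(u)$ be its monic denominator. The chain with space of states $V$ and twist $C\in G$ has commuting transfer matrices
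$$\mathsf T_L(u)=\operatorname{tr}_L\big(C_LR_{L,V}(u)\big).$$
They generate the Bethe algebra $B_C(V)\subset\operatorname{End}V$.

Every joint eigenvalue $(\mathsf t_L(u))_L$ obeys three evident constraints:

- it satisfies the fusion relations, that is, the relations of the Grothendieck ring;
- each $D_{L,V}(u)\mathsf t_L(u)$ is a polynomial;
- $\mathsf t_L(\infty)=\operatorname{tr}_LC$.

These define an affine scheme $Z_C(V)$ of finite type (§3). For $\mathfrak{sl}_2$ they include the determinant equations of Maillet and Niccoli [MN]. The programme of [MN0, MN] asks whether such equations are complete, and whether the conserved charges generate a basis from a single covector.

Call $V$ **real** if it is simple and $R_{V,V}(0)$ is the flip. By Schur's lemma this holds whenever $V\otimes V$ is simple. Every irreducible tensor product of Kirillov–Reshetikhin (KR) modules is real, including every homogeneous chain $W^{\otimes N}$ with $W$ a KR module (§2).

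**Theorem 1.** *Let $V$ be real and let $C$ be any regular semisimple element.*

*(a) The map $\mathcal O(Z_C(V))\to B_C(V)$ is an isomorphism. This algebra is a local complete intersection, and $V$ and $V^*$ are free of rank one over it. Thus every solution of the constraints has exactly one eigenvector up to scale.*

*(b) For $C\in H$, the eigenlines are in bijection with the tuples $(Q_1,\dots,Q_r)$ of monic polynomials for which the analytic Bethe ansatz expressions (6.1)–(6.2) obey the pole bounds.*

**Theorem 2.** *Let $V$ be real and let $C\in G$ be arbitrary, for instance $C=1$. The joint spectrum is exactly the set of points of $Z_C(V)$. The dimension of each generalized eigenspace is the length of $Z_C(V)$ at that point.*

**Corollary 3 (separated bases).** *Let $V_1,\dots,V_N$ be real and $C$ regular semisimple. There are products $\mathsf T_{n,h}(u)$ of shifted fundamental transfer matrices, $1\le h\le\dim V_n$, and a covector $\langle\omega|$ such that, for generic $\zeta_1,\dots,\zeta_N$, the covectors*
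$$\langle h_1,\dots,h_N|=\langle\omega|\prod_n\mathsf T_{n,h_n}(\zeta_n)$$
*form a basis of the dual of $\bigotimes_nV_n(\zeta_n)$. In this basis every eigenvector has, up to scale, the factorized wave function $\prod_n\mathsf t_{n,h_n}(\zeta_n)$.*

**Corollary 4 (simple spectrum).** *Let $V_1,\dots,V_N$ be KR modules that are irreducible over $\mathfrak g$, shifted so that Drinfeld's generators $J(x)$ act by zero. For all purely imaginary $\zeta_n$ and all regular $C$ in the compact form of $G$, the algebra $B_C$ is diagonalizable with simple spectrum on $\bigotimes_nV_n(\zeta_n)$.*

### Previous results

For $\mathfrak{sl}_2$, [MN] treats arbitrary spins with generic inhomogeneities. Tarasov [Ta] describes the periodic spectrum for arbitrary spins and inhomogeneities, and Mashanova-Golikova [MG] proves cyclicity for well-separated strings.

For $\mathfrak{gl}_n$, completeness without genericity assumptions is known for products of vector representations, by Mukhin–Tarasov–Varchenko [MTV] and Chernyak–Leurent–Volin [CLV]. For other representations of $\mathfrak{gl}_n$ and generic inhomogeneities, Ryan–Volin [RV] construct separated bases, and Ilin–Mashanova-Golikova–Rybnikov [IMR] prove cyclicity and the type A case of Corollary 4.

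For general $\mathfrak g$, in the quantum affine setting, Frenkel–Hernandez [FH] and Feigin–Jimbo–Miwa–Mukhin [FJMM] prove the necessary direction: eigenvalues have the form conjectured in [FR] and satisfy Bethe equations. Fundamental modules in simply-laced types can also be studied through quantum cohomology [MO]. The Gaudin analogue of Theorem 1(a) is due to Feigin–Frenkel–Rybnikov [FFR].

What is new here is sufficiency, multiplicity one and the presentation of the Bethe algebra, for all Lie types and all real modules, with no genericity assumption. I do not prove cyclicity for other twists, and the charges in Corollary 3 are not given explicitly.

### Plan

The pole conditions define a smooth variety (§4). Explicit first-order deformations then show that $V$ is locally free over $Z_C(V)$, possibly of rank zero at some points (§5). We attach Baxter polynomials to every point (§6). Moving an additional site around the spectral plane shows that the rank is always one (§§7–8).

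## 2. Background

We use the conventions of [GTLW] with $\hbar=1$. The currents are $\xi_i(u),x_i^\pm(u)$ for $i\in I$. We put $d_i=(\alpha_i,\alpha_i)/2$, and $L(a)$ is the shift of $L$. We use five known facts.

**(F1) $q$-characters** [Kn, FR, GTL1, HZ]. Let $Y_{i,a}$ and $A_{i,a}$ be the $\ell$-weights with $j$-th components
$$\Big(\frac{u-a+d_i/2}{u-a-d_i/2}\Big)^{\delta_{ij}},\qquad \frac{u-a+(\alpha_i,\alpha_j)/2}{u-a-(\alpha_i,\alpha_j)/2}.$$
Then $A_{i,a}$ is $Y_{i,a-d_i/2}Y_{i,a+d_i/2}$ times a product of $Y_{j,c}^{-1}$ with $j\ne i$ and $|c-a|<d_i/2$. The $A_{i,a}$ are multiplicatively independent.

The $q$-character embeds the complexified Grothendieck ring $K$ in $\mathbb C[Y_{i,a}^{\pm1}]$. A simple module $L$ has a dominant highest monomial $m_L$, and its other monomials are $m_L$ times products of the $A_{i,a}^{-1}$. The ring $K$ is polynomial in the classes of the fundamental modules $W_s=W_i(a)$, where $s=(i,a)\in I\times\mathbb C$. If $V,W$ are simple, so is $V\otimes W(b)$ for all but finitely many $b$.

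Sums $\sum_{m\in L}$ run over the monomials of $\chi_q(L)$, with multiplicity.

**(F2) Coproduct** [HZ, §2]. We have $\Delta\xi_i(u)\equiv\xi_i(u)\otimes\xi_i(u)$ modulo $\sum_{\beta>0}\mathsf Y_{-\beta}\otimes\mathsf Y_\beta$. Also $\Delta x_i^-(u)\equiv1\otimes x_i^-(u)$ modulo $\sum_{\beta>0}\mathsf Y_{-\beta}\otimes\mathsf Y$. The first formula and the antipode axiom show that $m_V^{-1}$ occurs in $V^*$ when $V$ is simple.

**(F3) KR modules** ([Na, He], transported to Yangians by [GTL1]). Let $W_i^{(k)}$ be the simple module with highest monomial $m=\prod_{l=0}^{k-1}Y_{i,-ld_i}$. Each of its other monomials is $mA_{i,d_i/2}^{-1}$ times a product of $A^{-1}$'s. For each $h$, the part of $m^{-1}\chi_q(W_i^{(k)})$ of degree at most $h$ in the $A^{-1}$'s is independent of $k\gg0$.

**(F4) R-matrices** [Dr, GTLW]. There are generically invertible meromorphic operators $\mathcal R_{L,V}(u)$, natural in $L$ and $V$, such that $\check{\mathcal R}=\mathrm{flip}\circ\mathcal R$ is a morphism $L(u)\otimes V\to V\otimes L(u)$. They satisfy the Yang–Baxter equation and
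$$\mathcal R_{L\otimes L',V}=\mathcal R_{L,V}\mathcal R_{L',V},\quad \mathcal R_{L,V\otimes W}=\mathcal R_{L,W}\mathcal R_{L,V},\quad \mathcal R_{L(a),V(b)}(u)=\mathcal R_{L,V}(u+a-b).$$
In right half-planes, vertical directions included, they are asymptotic to Drinfeld's series $\hat{\mathcal R}(u)=1+\Omega/u+\cdots$, where $\Omega$ is the Casimir tensor.

**(F5) The vacuum eigenvalue.** Let $V$ be simple with highest weight vector $v$, and write $\xi_i(u)v=\psi_i(u)v$. There is a homomorphism $m\mapsto\gamma_m=\gamma_m^V$ from monomials to nonzero meromorphic functions, compatible with shifts, such that
$$\gamma_{A_{i,a}}(u)=\psi_i(u+a),\qquad \operatorname{tr}_L(C_L\mathcal R_{L,V})\,v=\sum_{m\in L}C^{\operatorname{wt}m}\gamma_m\,v\quad(C\in H).$$
For simple $L$ we have $\mathcal R_{L,V}=\gamma_LR_{L,V}$, where $\gamma_L=\gamma_{m_L}$.

This is the Yangian form of a formula of [FR]. In the Gauss decomposition of [GTLW], only the abelian factor contributes to $\langle v^*|\mathcal R|v\rangle$. That factor is multiplicative in $\ell$-weights, and its intertwining relation with $x_i^+$ gives $\gamma_{A_{i,a}}$ [GTL2].

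**Lemma 2.1.**

*(a) Let $M$ be a highest weight module, and suppose $\operatorname{Re}a\ge\operatorname{Re}c$ for every $Y_{j,c}$ dividing $m_M$. Then $W_i^{(k)}(a)\otimes M$ is a highest weight module.*

*(b) All tensor powers of $W_i^{(k)}$ are simple.*

*(c) For simple $V$, there is a nonzero polynomial $D$ divisible by every $D_{W_i^{(k)},V}$.*

*Proof.* Put $L=W_i^{(k)}(a)$, and let $L'$ be the sum of its non-highest weight spaces. By (F2), $L'\otimes M$ is stable under the $\xi_j$ and $x_j^-$, and the $x_j^-$ act on the quotient as they do on $M$. So the submodule $M_0$ generated by the top vector satisfies $M_0+L'\otimes M=L\otimes M$.

Each monomial of $L'\otimes M$ is $m_Lm_MA_{i,a+d_i/2}^{-1}$ times further $A^{-1}$'s. Among its factors $A_{j,c}^{-1}$, choose one maximizing $\operatorname{Re}(c+d_j/2)$. Nothing cancels the resulting $Y_{j,c+d_j/2}^{-1}$, so the monomial is not dominant. Hence $(L\otimes M)/M_0=0$, proving (a). The same argument shows that a tensor power has only one dominant monomial, proving (b).

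At a pole of $R_{W_i^{(k)},V}$, the leading coefficient gives a nonzero morphism that kills the top vector. By (a), the poles therefore lie in a left half-plane independent of $k$. By (F4), the denominator divides $\prod_{l=0}^{k-1}D_{W_i,V}(u-ld_i)$. Only finitely many $l\ge0$ contribute zeros in that half-plane. This proves (c). ∎

**Lemma 2.2.** *Suppose $L$ and $V\otimes W$ are simple. Then $D_{L,V\otimes W}=D_{L,V}D_{L,W}$. If $V$ and $W$ are real, so is $V\otimes W$.*

*Proof.* After shifting $L$, it suffices to compare orders at $0$. Let $\rho_V,\rho_W$ be the leading coefficients of $\check R_{L,V},\check R_{L,W}$. The smallest subspace $L_0$ with $\operatorname{im}\rho_V\subset V\otimes L_0$ is the image of a nonzero morphism $V^*\otimes L\otimes V\to L$. So $L_0=L$. Hence $(1\otimes\rho_W)(\rho_V\otimes1)\ne0$, and the orders add.

The leading coefficients of $\check R_{V,W}$ and $\check R_{W,V}$ at $0$ are isomorphisms of simple modules. So neither has a pole, and their values are mutually inverse. Now evaluate at $0$ the identity
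$$\check R_{V\otimes W,V\otimes W}=(1\otimes\check R_{V,W}\otimes1)(\check R_{V,V}\otimes\check R_{W,W})(1\otimes\check R_{W,V}\otimes1).\qquad∎$$

## 3. The fusion scheme

Fix a real module $V$ of highest weight $\lambda$. Write $D_L=D_{L,V}$, and abbreviate the subscript $W_i$ to $i$. Let $\operatorname{ord}$ denote the order at $u=0$, and put
$$\nu(M)=\operatorname{ord}\mathcal R_{M,V}.$$
For simple $L$, this equals $\operatorname{ord}(\gamma_L/D_L)$. By (F4), the operators $T_L=\operatorname{tr}_L(C_L\mathcal R_{L,V})$ define a ring homomorphism on $K$ with $T_{L(a)}(u)=T_L(u+a)$.

Let $E_n$ be the vector space of tuples of polynomials $(p_i)$ with $\deg p_i\le\deg D_i+n$. A point of $E_n$ over a commutative algebra $\Lambda$ defines a ring homomorphism $[L]\mapsto t_L(u)$ on $K$ by
$$t_{W_i(a)}(u)=(\gamma_ip_i/D_i)(u+a).$$
For simple $L$, the quotient $\mathsf t_L=t_L/\gamma_L$ is rational. Indeed, by (F1) and (F5) it is a polynomial in shifts of the $p_i/D_i$ and the $\psi_i^{-1}$.

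Define the closed subscheme $Z_n\subset E_n$ by
$$D_L\mathsf t_L\in\Lambda[u]\quad\text{for all simple }L.\tag{3.1}$$
Since shifts of simple modules are simple, this is equivalent to
$$\operatorname{ord}t_L\ge\nu(L)\quad\text{for all simple }L.\tag{3.2}$$

Write $p_i/D_i=\sum_{k=0}^nf_{i,k}u^k+O(u^{-1})$, and let $\chi_i$ be the $G$-character of $W_i$. The $\chi_i$ freely generate $\mathbb C[G]^G$, and their differentials on $H$ are independent at regular points [St].

Let $E_C\subset E_0$ be the affine subspace $f_{i,0}=\chi_i(C)$, and put $Z_C=Z_C(V)=Z_0\cap E_C$. The transfer matrices make $V$ a module over $\mathcal O(Z_C)$, with image $B_C(V)$. Let $V_x$ be the generalized eigenspace at $x\in Z_C$.

**Proposition 3.1.** *The map $(f_{i,0}):Z_0\to\mathbb A^r$ is finite.*

*Proof.* The map is affine, so it suffices to check the valuative criterion of properness. Take a point over an algebraically closed non-archimedean field, with absolute value trivial on $\mathbb C$ and residue field $\mathbf k$. Suppose $|f_{i,0}|\le1$, but some coefficient of some $p_i$ has absolute value greater than $1$.

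Write $u^{-\deg D_i}p_i=\sum_np_{i,n}u^{-n}$. Choose $\varrho$ with $|\varrho|=\max_{i,\,n\ge1}|p_{i,n}|^{1/n}>1$. On series $\sum g_nu^{-n}$ with $|g_n|\le|\varrho|^n$, consider the ring homomorphism
$$g\mapsto\bar g=\sum_n\overline{g_n\varrho^{-n}}\,\sigma^n\in\mathbf k[[\sigma]].$$
It is unchanged by complex shifts of $u$, and it sends $1+u^{-1}\mathbb C[[u^{-1}]]$ to $1$. Applying it to asymptotic expansions, we see that $[L]\mapsto\bar t_L$ factors through $K/([W_i(a)]-[W_i])=\mathbb C[G]^G$.

By (3.1), $\bar t_L$ is a polynomial of degree at most $\deg D_L$. The characters of the modules $\bigotimes_iW_i^{(k_i)}$ span $\mathbb C[G]^G$. So by Lemma 2.1(c) the whole image ring has bounded degree, and hence consists of constants. But some $\bar t_i$ is nonconstant by the choice of $\varrho$. ∎

## 4. The pole conditions are smooth

For $M\ne0$ put $\nu'(M)=\operatorname{ord}\mathcal R_{M,V}^{-1}$ and $\mathfrak d(M)=-\nu(M)-\nu'(M)\ge0$. Call $M$ **transparent** if $\mathfrak d(M)=0$, that is, if the leading coefficient of $\mathcal R_{M,V}$ at $0$ is invertible.

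Neither $\nu$ nor $\nu'$ decreases on passing to a subquotient. Both are additive on a tensor product with a transparent factor. So the transparent simple modules span a subring $K^V\subset K$, graded by $\nu$. The module $V$ is transparent. So are all but finitely many $W_s$, because $R_{W_i,V}$ is rational.

Part (a) below is a Yangian version of a result of Kashiwara–Kim–Oh–Park [KKOP].

**Lemma 4.1.**

*(a) If $L$ is simple and $k\gg0$, all composition factors of $L\otimes V^{\otimes k}$ are transparent.*

*(b) We have $\nu(V^*)=-\nu(V)$. Moreover $[V][V^*]=1+\sum[S]$, where each $S$ is simple with $\nu(S)>0$.*

*Proof.* (a) It suffices to show that if $\mathfrak d(L)>0$, then every composition factor of $M=L\otimes V$ has smaller $\mathfrak d$. Let $\rho$ and $\rho'$ be the leading coefficients of $\check{\mathcal R}_{L,V}$ and its inverse. Then $\rho\rho'=0$.

Since $V$ is real, the leading coefficients of $\check{\mathcal R}_{M,V}$ and its inverse are nonzero multiples of $\rho\otimes1$ and $\rho'\otimes1$. Put $M_0=\ker\rho$. The first coefficient kills $M_0\otimes V$, and the second has image in $M_0\otimes V$. Hence $\nu(M_0)>\nu(M)$ and $\nu'(M/M_0)>\nu'(M)$. As $\mathfrak d(M)=\mathfrak d(L)$, the claim follows.

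(b) By (F4), $\mathcal R_{V^*,V}$ is the partial transpose of $\mathcal R_{V,V}^{-1}$. This gives the first claim. It also shows that $\mathcal R_{V\otimes V^*,V}$ is regular at $0$, with value
$$w\otimes\phi\otimes w'\mapsto\phi(w')\sum_le_l\otimes e^l\otimes w,$$
where $e_l,e^l$ are dual bases. So it vanishes at $0$ on the quotient of $V\otimes V^*$ by the trivial submodule. ∎

By (a), the ring $K[V^{-1}]=K^V[V^{-1}]$ is $\mathbb Z$-graded, and for simple $L$,
$$[L]\text{ is a sum of homogeneous elements of degree}\ge\nu(L).\tag{4.1}$$

Call a finite set $F\subset I\times\mathbb C$ *admissible* if it contains every $s$ with $W_s$ non-transparent, the ring $K_F=\mathbb C[\,[W_s]:s\in F]$ contains $[V]$, and $K_F[V^{-1}]$ is a graded subring. Such sets exist. Take the non-transparent $s$, and add the variables occurring in $[V]$ and in the homogeneous components of these $[W_s]$. The added variables are themselves homogeneous.

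Fix an admissible $F$. Let $\mathcal L(\Lambda)$ be the set of homomorphisms $\tau:K_F[V^{-1}]\to\Lambda((u))$ that send degree $e$ into $u^e\Lambda[[u]]$ for every $e$. By (4.1), we may regard $\tau$ as a tuple in $\prod_{s\in F}u^{\nu(W_s)}\Lambda[[u]]$.

**Proposition 4.2.** *For $N\gg0$ there is a smooth irreducible locally closed subvariety*
$$\mathcal L_N\subset\mathcal J=\prod_{s\in F}u^{\nu(W_s)}\mathbb C[[u]]/u^N\mathbb C[[u]]$$
*whose scheme-theoretic preimage under the jet map $E_n\to\mathcal J$, $p\mapsto(t_{W_s})_{s\in F}$, is $Z_n$ for every $n$. For $n\gg0$, $Z_n$ is smooth and irreducible.*

*Proof.* We first show that (3.2) is equivalent to $(t_{W_s})_{s\in F}\in\mathcal L(\Lambda)$.

If (3.2) holds, Lemma 4.1(b) shows that $u^{-\nu(V)}t_V$ is a unit of $\Lambda[[u]]$. So $t$ extends to $K^V[V^{-1}]$ and satisfies the degree condition.

Conversely, suppose the degree condition holds on $K_F[V^{-1}]$. The remaining generators $[W_s]$ are homogeneous, and they satisfy it by the definition of $E_n$. So it holds on $K[V^{-1}]$, and (4.1) gives (3.2).

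Now let $U=\operatorname{Spec}K_F[V^{-1}]$, an open subset of an affine space. Replacing $\tau(g)$ by $u^{-\deg g}\tau(g)$ for homogeneous $g$ identifies $\mathcal L(\Lambda)$ with $U(\Lambda[[u]])$. Thus $\mathcal L\cong U\times\mathbb A^\infty$ is integral and formally smooth.

On the other hand, $K_F[V^{-1}]$ is generated by $[V]^{\pm1}$ and finitely many homogeneous $g\in K_F$. Membership in $\mathcal L$ means that $u^{-\nu(V)}\tau(V)$ is a unit of $\Lambda[[u]]$ and that $\operatorname{ord}\tau(g)\ge\deg g$ for these $g$. These conditions involve finitely many Laurent coefficients of the tuple.

So for large $N$ we have $\mathcal L=\mathcal L_N\times\mathbb A^\infty$, with $\mathcal L_N$ locally closed in $\mathcal J$. As a retract of $\mathcal L$ of finite type, $\mathcal L_N$ is integral and smooth. Finally, the jet map is linear, and it is surjective for $n\gg0$ by Hermite interpolation. ∎

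## 5. Local freeness

Until §9, the twist $C\in H$ is regular. Fix $n\gg0$. A derivation $\partial:\mathcal O(Z_n)\to\operatorname{End}V$ means a linear map with $\partial(fg)=\partial(f)g+f\partial(g)$. It defines a self-extension of the $\mathcal O(Z_n)$-module $V$.

**Lemma 5.1.** *For $j\in I$ and $0\le k\le n$ there is a derivation $\partial_{j,k}$ with $\partial_{j,k}(f_{i,l})=\delta_{ij}\delta_{kl}\,\mathrm{id}_V$.*

*Proof.* We insert a derivative of the R-matrix between two monodromy matrices. Similar operators occur in Pozsgay's construction of currents [Po].

Take $W=W_j$ and work with formal series in $b^{-1}$. Put
$$\rho_L=\hat{\mathcal R}_{L,W}(u-b),\quad\theta_L=\rho_L^{-1}\partial_u\rho_L,\quad M_L=C_L\mathcal R_{L,V}(u),\quad M'=C_W\hat{\mathcal R}_{W,V}(b),$$
and define
$$\dot T_L=\operatorname{tr}_{L\otimes W}(\theta_LM_LM').$$
This is additive in exact sequences and compatible with shifts of $L$.

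By (F4), $\theta_{L\otimes L'}=\rho_{L'}^{-1}\theta_L\rho_{L'}+\theta_{L'}$. For simple $L'$, the Yang–Baxter equation gives $\rho_{L'}M_{L'}M'=M'M_{L'}\rho_{L'}$. The operator $\rho_{L'}$ commutes with $M_L$ and acts only on traced spaces. Hence
$$\dot T_{L\otimes L'}=\operatorname{tr}(\theta_LM_LM'M_{L'})+\operatorname{tr}(M_L\theta_{L'}M_{L'}M')=\dot T_LT_{L'}+T_L\dot T_{L'}.$$

Let $\dot T_L^{j,k}$ be the coefficient of $b^{-k-2}$. Then $T+\epsilon\dot T^{j,k}$, with $\epsilon^2=0$, is a shift-compatible homomorphism on the commutative ring $K$. In particular its values at different $u$ commute.

For simple $L$, the product $D_L\dot T_L^{j,k}/\gamma_L$ is polynomial, because the coefficients of $\theta_L$ are polynomial in $u$. From $\theta_L=-\Omega(u-b)^{-2}+O((u-b)^{-3})$ we get
$$\dot T_i^{j,k}/\gamma_i=-(k+1)\,(d\chi_i,d\chi_j)_C\,u^k\,\mathrm{id}_V+O(u^{k-1}).$$
So $T+\epsilon\dot T^{j,k}$ is a point of $Z_n$ over a commutative subalgebra of $(\operatorname{End}V)[\epsilon]$. It therefore defines a derivation.

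The Gram matrix $(d\chi_i,d\chi_j)_C$ is invertible. Thus the matrix of values of these derivations on the $f_{i,l}$ is block triangular, with invertible scalar diagonal blocks.

The entries of this matrix commute with $B_C(V)$. To see this, apply a derivation to $f_{i,l}g=gf_{i,l}$ and use that $f_{i,l}$ acts by a scalar. Left multiplication by an operator commuting with $B_C(V)$ preserves derivations. Multiplying by the inverse matrix gives the $\partial_{j,k}$. ∎

The next lemma is a variant of the lifting criterion of Auslander–Ding–Solberg [ADS].

**Lemma 5.2.** *Let $(\mathcal O,\mathfrak m)$ be a regular local ring of dimension at most $c$. Let $M\ne0$ be a finitely generated module killed by $f_1,\dots,f_c\in\mathfrak m$. Suppose there are self-extensions $0\to M\to M_k\to M\to0$, $1\le k\le c$, such that $f_j$ acting on $M_k$ induces $\delta_{jk}\,\mathrm{id}$ from the quotient to the submodule. Then $\dim\mathcal O=c$, and $M$ is free over $\mathcal O/(f_1,\dots,f_c)$.*

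*Proof.* Let $(P,d)$ be a minimal free resolution of $M$. Choose maps $h_j$ of degree $1$ with $dh_j+h_jd=f_j$. Represent $M_k$ by a map $\eta_k$ of degree $-1$ that anticommutes with $d$.

Then $\eta_kh_j+h_j\eta_k$ is a chain map inducing $\delta_{jk}$ on $M$. By minimality,
$$\eta_kh_j+h_j\eta_k=\delta_{jk}\quad\text{on }\bar P=P/\mathfrak mP.$$
So if $z\in\bar P$ is killed by all the $\eta_k$, then $\eta_c\cdots\eta_1h_1\cdots h_cz=z$. Taking $0\ne z\in\bar P_0$ gives $P_c\ne0$, whence $\dim\mathcal O=c$.

For $z\in\bar P_1$, the element $z-\sum_kh_k\eta_kz$ is killed by all the $\eta_j$. It vanishes, because $P_{c+1}=0$. Nakayama's lemma gives $P_1=\sum h_kP_0$, and hence $dP_1=\sum f_kP_0$. ∎

**Proposition 5.3.** *Each $V_x$ is free over $\mathcal O_{Z_C,x}$. The codimension of $\mathcal L_N$ in $\mathcal J$ is $\dim E_C$. Consequently $Z_C$ is a local complete intersection, and $Z_0\to\mathbb A^r$ is finite and flat.*

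*Proof.* Suppose $V_x\ne0$. The finite scheme $Z_C$ is cut out of the smooth variety $Z_n$ by $c=r(n+1)$ equations $f_{i,l}=\mathrm{const}$. So $\dim Z_n\le c$. Lemmas 5.1 and 5.2 give freeness and $\dim Z_n=c$.

Such an $x$ exists, and $\mathcal L_N$ is irreducible. Its codimension is therefore $\dim E_n-c=\dim E_C$. Thus $Z_0$ is locally cut out of $E_0$ by $\dim E_0-r$ equations. By Proposition 3.1 it is Cohen–Macaulay of pure dimension $r$, and hence flat over $\mathbb A^r$. ∎

Let $\operatorname{rk}(x)=\dim V/\mathfrak m_xV\ge0$ be the rank of $V_x$. It remains to prove that $\operatorname{rk}(x)=1$ for every $x\in Z_C$.

## 6. Baxter polynomials

For a point of $Z_C$, we seek series $y_i(u)=C^{\omega_i}+O(u^{-1})$ such that, as asymptotic expansions,
$$t_L(u)=\sum_{m\in L}\gamma_m(u)\,m(y),\qquad\text{where } Y_{i,a}(y)=y_i(u+a).\tag{6.1}$$
It suffices to impose this for $L=W_i$. At each order in $u^{-1}$ we get a linear system with the invertible matrix $\partial\chi_i/\partial C^{\omega_j}$. So the solution exists and is unique.

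There are then unique formal expressions $Q_i=u^{v_i}(1+O(u^{-1}))$ with
$$y_i(u)=C^{\omega_i}\,\frac{Q_i(u-d_i/2)}{Q_i(u+d_i/2)}.\tag{6.2}$$
The $v_i$ and the coefficients of the $Q_i$ are regular functions on $\tilde Z=Z_0\times_{\mathbb A^r}H^{\rm reg}$.

**Proposition 6.1.** *At every point of $Z_C$, each $Q_i$ is a polynomial.*

*Proof.* We pass to the limit of long KR modules, an idea used in [HJ, FH]. Take $D$ from Lemma 2.1(c), and put $e=\deg D+1$. We show that the $e$-th derivative of $Q_i$ vanishes.

This condition is closed, so we may work over the function field of an irreducible component of $\tilde Z$. By flatness, this field is a finite extension of $\mathbb C(H)$. Give it a non-archimedean absolute value, trivial on $\mathbb C$, with all $|C^{-\alpha_j}|<1$, and complete it.

Put $q(u)=Q_i(u+d_i/2)$. By (6.1),
$$\mathsf t_{W_i^{(k)}}(u)=C^{k\omega_i}\,\frac{q(u-kd_i)}{q(u)}\,X_k(u),$$
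where $X_k$ is the evaluated normalized $q$-character.

In a term of $X_k$ of weight $-\beta$, the coefficient of $u^{-l}$ is $C^{-\beta}$ times an element of a finite-dimensional complex subspace that depends only on $l$. Such a subspace is bounded. So by (F3), $X_k$ converges coefficientwise to a series $X$ with nonzero constant term.

Each coefficient of $D(u)X(u)q(u+c)/q(u)$ is a polynomial in $c$. By (3.1), the coefficients of negative powers of $u$ tend to zero along $c=-kd_i$. Since the absolute value is trivial on $\mathbb C$, Lagrange interpolation shows that they vanish identically.

Differentiate $e$ times at $c=0$. Then $DXq^{(e)}/q$ is a polynomial in $u$, and it is $O(u^{-1})$. So it is zero. ∎

Call $\beta(x)=\sum_iv_i\alpha_i$ the **depth** of $x$. Expanding (6.1) gives
$$t_L(u)=\operatorname{tr}_LC+u^{-1}\sum_{m\in L}C^{\operatorname{wt}m}\,(\operatorname{wt}m,\lambda-\beta(x))+O(u^{-2}).\tag{6.3}$$
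Comparison with $\hat{\mathcal R}=1+\Omega/u+\cdots$ shows that $V_x$ has weight $\lambda-\beta(x)$. By (F5), the unique point of depth zero, the *vacuum*, has $V_x=\mathbb Cv$. So it has rank one.

## 7. Adding a site

Let $W$ be another real module, and put $V_b=V\otimes W(b)$. For all but finitely many $b$, this module is real and has denominators $D_{L,V}(u)D_{L,W}(u-b)$.

With these denominators, (3.1) defines a closed subscheme $\mathcal Z$ of an affine space over the $b$-line. Its general fibre is $Z_C(V_b)$. For large $b$, the partial fraction decomposition
$$\mathsf t_i(u)=\chi_i(C)+\frac{\pi_i(u)}{D_{W_i,V}(u)}+\frac{\pi_i'(u-b)}{D_{W_i,W}(u-b)}$$
identifies $E_C(V_b)$ with $E_C(V)\times E_C(W)$.

**Lemma 7.1.** *Let $x\in Z_C(V)$ and $z\in Z_C(W)$, and let $\mathcal U$ be a sufficiently small neighbourhood of $(x,z)$. For large imaginary $b$, the set $Z_C(V_b)\cap\mathcal U$ is nonempty. Each of its points has rank $\operatorname{rk}(x)\operatorname{rk}(z)$ and depth $\beta(x)+\beta(z)$.*

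*Proof.* Choose admissible sets $F$ for $V$ and $F'$ for $W$. Homogeneous generators of $K_F[V^{-1}]$ can be written using finitely many $V$-transparent simple modules $S$, including $V$ itself.

For large imaginary $b$, each $\mathcal R_{S,W}(u-b)$ is close to the identity near $u=0$. So these generators keep their degrees in the grading defined by $V_b$. The same holds with the two sites exchanged. Therefore $F\sqcup(F'+b)$ is admissible for $V_b$, and $\mathcal L(V_b)=\mathcal L(V)\times\mathcal L(W)$.

Thus $Z_C(V_b)$ is the preimage of $\mathcal L_N(V)\times\mathcal L_N(W)$. By (F4), the jet map converges to the product of the two jet maps. By Proposition 5.3, we are perturbing an isolated solution of a holomorphic system with as many equations as unknowns. So the total length in $\mathcal U$ is conserved. It equals $\ell(x)\ell(z)$, where $\ell$ denotes local length.

The operators representing the coordinates $\pi_i,\pi_i'$ converge to those of the two separate chains. So the generalized eigenspaces over $\mathcal U$ have total dimension $\operatorname{rk}(x)\operatorname{rk}(z)\ell(x)\ell(z)$. Upper semicontinuity of corank bounds every rank in $\mathcal U$ by $\operatorname{rk}(x)\operatorname{rk}(z)$. Hence all these ranks equal that number.

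Finally, the $u^{-1}$ coefficients of the $\mathsf t_i$ add under the partial fraction decomposition. By (6.3), they are linear in $(\lambda,\beta)$ and determine $\beta$ for given $\lambda$. Depths are discrete, so they add too. ∎

Let $\Gamma\subset\mathcal Z$ be an irreducible curve on which $b$ is nonconstant, and let $\bar\Gamma$ be its smooth projective model. Rank and depth are constant outside a finite subset of $\Gamma$. The coefficients of the $Q_i$ are rational functions on $\bar\Gamma$, since $b$ enters the recursion for (6.1) polynomially.

**Lemma 7.2.** *Let $P\in\bar\Gamma$.*

*(a) If $b(P)\ne\infty$, the roots of the $Q_i$ are bounded near $P$.*

*(b) If $b(P)=\infty$, the points of $\Gamma$ converge at $P$ to a pair $(x',z')\in Z_C(V)\times Z_C(W)$. The roots for $x'$ are the finite limits of the roots $\zeta$ of the $Q_i$. The roots for $z'$ are the finite limits of the differences $\zeta-b$.*

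*Proof.* Near $P$, the roots are Puiseux series. For a convergent Puiseux series $\eta$, let $Q_i^\eta$ be the monic polynomial whose roots are the finite limits of $\zeta-\eta$. Off a finite set, $y_i(u+\eta)$ converges locally uniformly to the function (6.2) formed from $Q_i^\eta$.

In case (b), take $\eta=0$ and $\eta=b$. In case (a), suppose some root is unbounded and take it as $\eta$. In these three cases $\psi_i^V(u+\eta)\psi_i^W(u+\eta-b)$ tends to $\psi_i^V$, $\psi_i^W$ and $1$ respectively. So $\mathsf t_L(u+\eta)$ converges to the normalized expression (6.1) for $Q^\eta$ and for the module $V$, $W$ or $\mathbb C$.

By the maximum principle on large circles, the limit satisfies (3.1) for that module. Cauchy's formula gives convergence of the polar parts. This proves (b).

In case (a), the limits have no poles, so they are constant. Uniqueness in (6.1) then forces every $Q_i^\eta=1$. This is absurd, since one of them vanishes at $0$. ∎

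## 8. The rank is one

Suppose some point has rank different from $1$. Among all real $V$, all regular $C\in H$ and all such points, choose one whose depth $\beta$ has minimal height. Then $\beta\ne0$.

Fix this $C$ and $\beta$. Call $(V,x)$ **critical** if $V$ is real and $x\in Z_C(V)$ has depth $\beta$ and rank different from $1$.

Call an index $j\in I$ **frozen** if, for every critical $(V,x)$ and all but finitely many $b$, the Baxter polynomials of $x$ are also those of a critical point for $V\otimes W_j(b)$. We show that every index is frozen, and that this is impossible.

**Step 1. If $(V,x)$ is critical, then $\lambda_V-\beta$ is dominant.**

Replace $C$ by $s_iC$, where $s_i$ is a simple reflection. This conjugates the transfer matrices, so it preserves $Z_C$ and all ranks. By (6.3), it replaces $\lambda_V-\beta$ by $s_i(\lambda_V-\beta)$. If this weight were not dominant, some $s_i$ would lower the height of the depth.

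**Step 2. If $\omega_j-\beta$ is not dominant, then $j$ is frozen.**

For any $j$ and any critical $(V,x)$, apply §7 with $W=W_j$. Lemma 7.1 gives a sequence of critical points tending to $(x,\text{vacuum})$, with $b$ imaginary and tending to infinity. After passing to a subsequence, they lie on one curve $\Gamma$ and tend to one point $P_0\in\bar\Gamma$. All but finitely many points of $\Gamma$ are critical.

Let $P\in\bar\Gamma$ lie over $b=\infty$. By Lemmas 7.1 and 7.2, its limit $(x',z')$ satisfies
$$\operatorname{rk}(x')\operatorname{rk}(z')\ne1,\qquad\beta(x')+\beta(z')=\beta.$$
Minimality leaves two possibilities:

- **(A)** $(V,x')$ is critical, and all roots stay bounded.
- **(B)** $(W_j,z')$ is critical, and all roots tend to infinity with $b$.

The point $P_0$ is of type (A). If type (B) never occurs, the coefficients of the $Q_i$ have no poles on $\bar\Gamma$, by Lemma 7.2(a). They are then constant, and equal to those of $x$.

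So $j$ is frozen as soon as (B) is excluded. If $\omega_j-\beta$ is not dominant, Step 1 excludes it.

**Step 3. Frozen indices separate the pole conditions.**

Let $J$ be a set of frozen indices, $(V,x)$ a critical pair and $L$ a simple module. Write each monomial of $L$ as $m_Lcc'$, where $c$ collects the factors $A_{j,a}^{-1}$ with $j\in J$, and $c'$ collects the others. Let $t_L^c$ be the part of (6.1) with given $c$. We claim that
$$\operatorname{ord}t_L^c\ge\nu(L)\quad\text{for every }c.\tag{8.1}$$

For $\mathbf b\in\mathbb C^J$ put $g_c(u;\mathbf b)=\prod_{j\in J}\gamma_c^{W_j}(u-b_j)$. By (F5), a factor $A_{j,a}^{-1}$ contributes
$$\frac{u+a-b_j-d_j/2}{u+a-b_j+d_j/2}.$$
So the rational functions $g_c(0;\cdot)$ are pairwise non-proportional. Their $N$-th tensor powers are therefore linearly independent when $N$ is the number of $c$'s that occur.

Add $N|J|$ sites one at a time, keeping the same Baxter polynomials. For a Zariski dense set of $(\mathbf b_1,\dots,\mathbf b_N)$, this is possible and the new denominators do not vanish at $0$. Then (3.1) gives
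$$\operatorname{ord}\sum_ct_L^c(u)\prod_{l=1}^Ng_c(u;\mathbf b_l)\ge\nu(L).$$
If (8.1) failed, the lowest Laurent coefficient would contradict linear independence.

**Step 4. Every index is frozen.**

If $\omega_j-\beta$ were dominant for two different $j$, then $-\beta$ would be dominant, which is impossible. So Step 2 covers all indices except possibly one, $j_0$, for which $\omega_{j_0}-\beta$ is dominant. In that case $\beta$ is not a multiple of $\alpha_{j_0}$. Hence some frozen index $j\ne j_0$ has $v_j>0$.

Apply (8.1) with $J=\{j\}$, $L=W_j(a)$ and $c=1$. By (F3), only the highest monomial contributes. So $D_{W_j,V}\,y_j$ is a polynomial for every critical pair $(V,x)$.

In each coset of $d_j\mathbb Z$ that contains roots of $Q_j$, the leftmost root $\zeta$ produces a pole of $y_j$ at $\zeta-d_j/2$. Thus all roots of $Q_j$ lie in
$$\Sigma_V=\{\text{zeros of }D_{W_j,V}\}+d_j/2+d_j\mathbb Z.$$

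Now take the curve $\Gamma$ of Step 2 for $W=W_{j_0}$. At its general point, the roots of $Q_j$ lie in $\Sigma_V\cup(b+\Sigma_W)$. Along the sequence tending to $P_0$, these roots converge while $|\operatorname{Im}b|\to\infty$. So they eventually lie in the closed discrete set $\Sigma_V$, and are eventually constant.

Hence $Q_j$ is constant on $\Gamma$. Since $v_j>0$, type (B) cannot occur. So $j_0$ is frozen.

**Step 5. The contradiction.**

Apply (8.1) with $J=I$. Every single monomial $m$ of every simple $L$ then satisfies
$$\operatorname{ord}\big(\gamma_m\,m(y)\big)\ge\nu(L).$$
If $L$ is transparent, then $\nu(L)=\operatorname{ord}\gamma_L$, and so $\operatorname{ord}m_L(y)\ge0$. In particular $\operatorname{ord}m_V(y)\ge0$. The monomial $m_V^{-1}$ of $V^*$ gives the opposite inequality, by Lemma 4.1(b). So $\operatorname{ord}m_V(y)=0$.

By Lemma 4.1(a), for each $(i,a)$ the simple module with highest monomial $Y_{i,a}m_V^k$ is transparent when $k\gg0$. Hence $y_i$ is regular at $a$. So the $y_i$ have no poles, all $Q_i=1$, and $\beta=0$. This is a contradiction.

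Therefore every point of $Z_C(V)$ has rank one. ∎

## 9. Proofs of the main statements

**Theorem 1.** Conjugate $C$ into $H$. By Proposition 5.3 and §8, $V$ is free of rank one over $\mathcal O(Z_C)$. In particular the action is faithful. A finite local complete intersection is Gorenstein, so $V^*$ is also free and each eigenspace is a line.

Part (b) follows from Proposition 6.1 and the uniqueness in (6.1)–(6.2). Conversely, any monic $Q_i$ whose expressions satisfy (3.1) define a point of $Z_C$. ∎

**Theorem 2.** Let $f\in\mathcal O(Z_0)$. Its characteristic polynomial on $V$ is regular in $C\in G$. By finite flatness, so is its characteristic polynomial on $\mathcal O(Z_C)$. The two agree for regular semisimple $C$, and hence for all $C$. Now choose $f$ separating the points of the given fibre. ∎

**Corollary 3.** The algebra $B_C(V_n)$ is spanned by products of values of the $\mathsf T_{W_i}$ at regular points. Choose a basis $\mathsf T_{n,h}(0)$ of such products. By Theorem 1 it has $\dim V_n$ elements, and there is a cyclic covector $\langle\omega_n|$. Put $\langle\omega|=\bigotimes_n\langle\omega_n|$.

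Let all differences $\zeta_m-\zeta_n$ tend to infinity. Since $R(\infty)=1$, each $\mathsf T_{n,h}(\zeta_n)$ tends to the corresponding one-site operator. The determinant of the stated covectors is therefore a rational function with a nonzero limit. ∎

**Corollary 4.** The required shift exists because the adjoint representation occurs once in $\operatorname{End}V_n$.

Give $\mathsf Y$ the Hopf $*$-structure with $x^*=-x$ and $J(x)^*=J(x)$ for $x$ in the compact form. Each $V_n(\zeta_n)$ is unitary, so their tensor product is unitary, and hence semisimple, in any order. By Lemma 2.1(a), it is a highest weight module in some order. So it is simple, in every order because $K$ is commutative. It is real by Lemma 2.2.

Uniqueness of Drinfeld's series gives, coefficientwise,
$$\hat{\mathcal R}(u)^{*\otimes*}=\hat{\mathcal R}(-u)^{-1}=(S\otimes1)\hat{\mathcal R}(-u),$$
where $S$ is the antipode. For $C$ in the compact form, it follows that $T_L(u)^*=T_{L'}(-u)$ as formal series. Here $L'$ is the conjugate space of $L$, with $a\in\mathsf Y$ acting as $S(a)^*$.

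Thus $B_C$ is a commutative $*$-algebra of operators, and so it is diagonalizable. Its eigenspaces are lines by Theorem 1. ∎
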